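\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\Vote}{\mathrm{Vote}}
\newcommand{\Clean}{\mathrm{Clean}}

\title{Spectral Clustering of Arbitrary Graphs in Sublinear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A spectral clustering oracle reports the cluster of a given vertex after reading a small part of the graph. Known oracles need either that the whole graph splits into expanders, or that the ratio between the inner spectral gap $\lambda$ and the outer conductance $\eps$ of the clusters grows with $\log n$. We remove both assumptions. In an arbitrary regular or bounded-degree graph, our oracle recovers each cluster of size at least $n/k$ for which $\lambda/\eps$ exceeds a constant, and misses only an $O(\eps/\lambda)+o(1)$ fraction of it. For any fixed $\delta>0$ and $k\le n^{1-\delta}$, preprocessing takes time $n^{\delta}\sqrt{nk}/\lambda$. A query takes time $n^{1/2+\delta}/\lambda$, or $O(n^{\delta}\sqrt{n/k}/\lambda)$ for balanced clusters. We also obtain the guarantee of Cheeger's inequality in sublinear time: in time $n^{1/2+\delta}/\eps$ we distinguish graphs with a balanced cut of conductance $\eps$ from graphs in which all cuts of constant balance have conductance $\Omega(\sqrt{\eps})$. Both results rest on a damped power method, which suppresses localised eigenvectors and can be simulated at the cost suggested by the birthday paradox.
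\end{abstract}

\section{Introduction}
Spectral clustering finds groups of well-connected vertices from the bottom of the spectrum of the graph Laplacian. Macgregor~\cite{mac} showed that the eigenvectors need not be computed: on a well-clustered graph, a few runs of the power method give a good embedding in nearly-linear time. One can go faster still by not reading the whole graph. A \emph{clustering oracle}~\cite{gklms,kkw} simulates the power method with random walks, and labels a queried vertex in time close to $\sqrt n$.

Let $\lambda$ be the spectral gap inside a cluster and let $\eps$ be its outer conductance. To our knowledge, every existing oracle makes at least one of two assumptions.
\begin{enumerate}
\item The ratio $\lambda/\eps$ is $\Omega(\log n)$, so a random walk mixes in its cluster before it leaves.
\item The entire graph is partitioned into $k$ expanders, so its spectrum has a gap after the $k$th eigenvalue.
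\end{enumerate}
The first fails as soon as a constant fraction of the edges run between clusters. The second can be destroyed by changing a handful of edges, and says nothing about a graph with some good clusters and an unstructured remainder.

We show that neither assumption is needed. Theorem~\ref{thm:main} gives an oracle which recovers each polynomially large cluster whose ratio $\lambda/\eps$ exceeds a constant, whatever the rest of the graph looks like. Theorem~\ref{thm:cheeger} uses the same method to decide whether a graph has a sparse balanced cut, with the square-root loss of Cheeger's inequality and no loss depending on $n$.

\subsection{Sketch of Our Approach}
When $\lambda/\eps$ is constant, a walk which is long enough to mix stays in its cluster with probability only $n^{-\Theta(\eps/\lambda)}$. Existing oracles recover this weak signal as follows.
\begin{enumerate}
\item Estimate inner products between walk distributions by counting collisions.
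\item Invert the decay of the top eigenvalues to obtain a spectral embedding.
\item Cluster the embedded points.
\end{enumerate}
A general graph may contain small sets which hold a walk for a long time. These \emph{traps} create polynomially many large eigenvalues and can dominate the collision counts. Recognising a trap of size $N$ costs about $\sqrt N$ steps, and traps may exist at every scale. We therefore cannot check for all of them at every step of $\sqrt n$ walks.

We proceed in three stages.
\begin{enumerate}
\item Run the power method with a geometrically decreasing cap on the norm of every row, and damp the rows which exceed it. The cap itself bounds the variance of the collision counts used to enforce it. The damping, averaged over time, removes all traps up to a given size and hardly affects large clusters.
\item Run a branching walk which is damped heavily at first, when there are few walkers, and more lightly as the walkers multiply. The total cost is close to the birthday bound. Since the damping only decreases along the walk, a log-convexity argument shows that the signal of each cluster survives.
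\item Extract the clusters from the resulting embedding by sweep cuts and majority votes.
\end{enumerate}
The first two stages are the main technical contribution.

\subsection{Related Work}
For algorithms which read the whole graph, Peng et al.~\cite{psz} and Macgregor and Sun~\cite{ms} bound the error of spectral clustering in terms of the ratio between $\lambda_{k+1}$ and the $k$-way expansion $\rho(k)$. The algorithm of~\cite{mac} assumes $\lambda_{k+1}=\Omega(1)$, $\rho(k)=O(1/\log n)$ and balanced clusters. Local algorithms~\cite{zlm,oz} allow an arbitrary remainder, but need a logarithmic gap and time at least the size of the cluster. Makarychev et al.~\cite{mmv} handle a planted spectral expander under a constant gap by semidefinite programming.

Sublinear algorithms begin with the expansion tester of Goldreich and Ron~\cite{gr}, which was analysed in~\cite{cs,ks,ns}. It is only required to accept true expanders, and may reject a graph because of a few traps. Kale et al.~\cite{kps} allow noise at the price of a factor $\log n$ in the conductance. The cluster tester of Czumaj et al.~\cite{cps} and the robust oracle of Peng~\cite{peng} also need a gap which grows with $\log n$.

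Chiplunkar et al.~\cite{ckkmp} removed this factor for testing exact clusterability. For graphs which split into $k$ expanders of conductance $\varphi$ and comparable size, Gluch et al.~\cite{gklms} gave an oracle with error $O(\eps\log k/\varphi^3)$. In the same setting, Kapralov et al.~\cite{kkw} reduced the query time to about $(n/k)^{1/2+O(\eps/\varphi^2)}$, and Shen et al.~\cite{szph} reduced the memory. Our oracle is within a factor $n^\delta$ of the birthday bound, with no assumption on the graph outside the cluster being recovered.

We use several classical ideas: collision counting~\cite{gr}, the Doob transform, Nash's derivation of heat kernel bounds~\cite{nash}, the log-convexity method of Agmon and Nirenberg~\cite{an}, Nystr\"om sampling~\cite{ws}, repeated sweep cuts~\cite{kvv,st}, and majority decoding as in expander codes~\cite{ss}. Zhang~\cite{zhang} proposed learning a diagonal perturbation to suppress localised eigenvectors, as a heuristic on the full matrix.

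\section{Preliminaries}
Let $G$ be a $d$-regular graph on a set $V$ of $n$ vertices, with symmetric adjacency matrix $w$. Loops and parallel edges are allowed, so a graph of maximum degree $d$ is covered by adding loops. In unit time an algorithm can draw a uniform vertex, or a uniform neighbour of a given vertex. None of our bounds depend on $d$.

The normalised Laplacian is $N=I-w/d$, with eigenvalues $\lambda_1\le\dots\le\lambda_n$. The lazy walk matrix is $M=I-N/2$, and $0\preceq M\preceq I$. We write $e_x$ for a standard basis vector, $\one_S$ for an indicator vector and $\ov S$ for $V\setminus S$. For a matrix $W$ we let $W(X,Y)=\sum_{x\in X,y\in Y}W(x,y)$. Unmarked norms are Euclidean.

Throughout, $n$ is sufficiently large, and $\Ot$ hides factors polynomial in $\log n$. An event holds \emph{with high probability} if it fails with probability at most $n^{-C}$, where $C$ is any desired constant. By the Chernoff bound, a sum of independent indicators with mean $\mu$ is at most $1.01\mu+O(\log n)$ with high probability.

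\subsection{Conductance and Clusters}
The conductance of $S$ is $\Phi(S)=w(S,\ov S)/(d|S|)$. The $k$-way expansion $\rho(k)$ is the minimum of $\max_i\Phi(S_i)$ over all partitions $S_1,\dots,S_k$ of $V$. For a function $f$ with values in a Euclidean space, let $f_S$ be its mean on $S$ and let $\Var_S(f)=\sum_{x\in S}\norm{f(x)-f_S}^2$.

\begin{definition}
Let $0<\lambda\le1$. A set $S$ is a \emph{$(\lambda,\eps)$-cluster} if $\Phi(S)\le\eps$, and every function $f$ from $S$ to a Euclidean unit ball satisfies
\[
\lambda\Var_S(f)\le\frac1d\sum_{\{x,y\}\subseteq S}w(x,y)\norm{f(x)-f(y)}^2+4\eps|S|.
\]
\end{definition}

This definition involves only the edges which meet $S$. It holds if $\Phi(S)\le\eps$ and the induced graph, made $d$-regular with loops, has spectral gap at least $\lambda$. By Cheeger's inequality, inner conductance $\varphi$ gives $\lambda=\varphi^2/2$. The additive term makes the definition robust: after $\eps d|S|$ arbitrary insertions or deletions of edges meeting $S$, the set is still a $(\lambda,2\eps)$-cluster. It also covers the usual gap assumption.

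\begin{lemma}\label{lem:gap}
Every part of a partition attaining $\rho(k)$ is a $(\lambda,\rho(k))$-cluster, for any $0<\lambda\le\min\{1,\lambda_{k+1}-2\rho(k)\}$.
\end{lemma}

We will only use the following consequence of the definition.

\begin{lemma}\label{lem:mix}
Let $S$ be a $(\lambda,\eps)$-cluster. Then $M^\tau(S,\ov S)\le\eps\tau|S|/2$ for all $\tau\geq 0$, and every $f$ from $V$ to a Euclidean unit ball satisfies
\[
\sum_{x\in S}\norm{M^\tau f(x)-f_S}^2\le2e^{-\lambda\tau/2}\Var_S(f)+(4\eps\tau+8\eps/\lambda)|S|.
\]
The first bound needs only $\Phi(S)\le\eps$.
\end{lemma}

\subsection{Clustering Oracles}
A clustering oracle consists of a preprocessing step and a procedure which returns a label for any queried vertex. The labels must come from one partition of $V$, which depends on $G$ and the random bits but not on the queries. Some random bits are attached to vertices. These can be read from a shared random string, or drawn when first needed and then stored.

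\subsection{The Power Method by Sampling}
We represent a row of a matrix power by a sparse random vector. Let $(X_x)_{x\in V}$ be random vectors with non-negative entries and means $m_x$. The family has \emph{grain} $(g_x)_{x\in V}$ if
\[
\E\ip{X_x}{z}^2\le g_x\norm{z}\ip{m_x}{z}
\qquad\text{and}\qquad
\E\ip{X_x}{X'_y}^2\le g_xg_y\ip{m_x}{m_y}
\]
for all $x,y\in V$ and all fixed non-negative vectors $z$. Here $X_y'$ is an independent copy of $X_y$. Taking $z=m_x$ shows that $\norm{m_x}\le g_x$. The family $X_x=e_x$ has grain $1$.

\begin{lemma}\label{lem:grain}
\begin{enumerate}
\item[(a)] Suppose $(X_x)$ has constant grain $g$, and let $K$ be a substochastic matrix. Let $Y_x$ be a sample of $X_y$ with $y\sim K(x,\cdot)$, where $Y_x=0$ with the remaining probability. Let $u_x=\E Y_x$. Then the averages of $h$ independent copies of $Y_x$ form a family of grain $\norm{u_x}+g/h$.
\item[(b)] If $(X_x)$ has grain $(g_x)$ and $\xi_x>0$ is a scalar independent of $X_x$, then $(\xi_xX_x)$ has grain $g_x\,\E\xi_x^2/\E\xi_x$.
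\end{enumerate}
\end{lemma}

Part (a) is the birthday paradox: $h$ samples keep pace with a drop of the squared norm by a factor $h^2$.

\section{Algorithm Description and Analysis}\label{sec:analysis}
We first construct an embedding which can be evaluated locally in any graph. We then use it to recover clusters and to detect sparse balanced cuts. Proofs which are not given here or above are in the Appendix.

Fix $\delta\in(0,1/2)$. We choose constants in the following order.
\begin{itemize}
\item $\beta=10^{-6}\delta$ and $\eta_0=10^{-7}\beta$, and $q\ge10$ is an even integer with $e^{-q/800}\le\beta/4$.
\item $\gamma>0$ is small, and $R=n^\gamma$. The exponents hidden in $R^{O(1)}$ will depend only on $q$. We can therefore choose $\gamma$ so that all such factors are at most $n^{\delta/2}$.
\item $\theta>0$ is small in terms of the above. We set $a=\lceil\ln(4/\theta)\rceil$ and $\sigma=\eta_0\gamma^3/(100a)$, and take $\theta$ small enough that $\theta\le\sigma$.
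\item $\eta\in(0,\sigma)$ is small in terms of all the above.
\end{itemize}
Constants hidden in $O(\cdot)$ may depend on $\delta$.

\subsection{Embedding the Vertices with a Damped Power Method}\label{sec:embed}
In this subsection the graph is arbitrary. We are given an integer $\tau\ge1$ and a size $s$ with $R^2\le s\le n$, and we set $W=M^\tau$. Algorithm~\ref{alg:damp} samples one row of a damped power of $W$. Every call uses new random bits.

\begin{algorithm}[ht]
\caption{\textsc{DampedPower}$(x,t)$}\label{alg:damp}
\smallskip
If $t=0$, return $e_x$. Otherwise, let $\xi=\theta/4$ if \textsc{Flag}$(x,t)$ is true, and $\xi=1$ if it is false. Return $\xi\cdot\textsc{Average}(x,t)$.

\smallskip
\textsc{Average}$(x,t)$: draw $\lceil100/\theta\rceil$ independent vertices $y\sim W(x,\cdot)$, and return the average of the vectors \textsc{DampedPower}$(y,t-1)$.

\smallskip
\textsc{Flag}$(x,t)$: compute $16a+1$ inner products, each between two calls of \textsc{Average}$(x,t)$. Return true if their median exceeds $\theta^{2t}/8$.
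\smallskip
\end{algorithm}

Let $v_t(x)$ and $u_t(x)$ be the expectations of \textsc{DampedPower}$(x,t)$ and \textsc{Average}$(x,t)$. Let $p_t(x)$ be the probability that \textsc{Flag}$(x,t)$ is true, and let $\omega_t(x)=\E\xi$. These quantities are deterministic. We have $u_t=Wv_{t-1}$, and the matrix with rows $v_t(x)$ is
\[
P_t=\mathrm{diag}(\omega_t)\,W\cdots\mathrm{diag}(\omega_1)\,W,
\]
which has operator norm at most $1$.

Let $J$ be the largest integer with $R^{J+1}\le s$. Then $1\le J\le1/\gamma$ and $s/R^2<R^J\le s/R$. For $1\le j\le J$, let $L_j$ be the least integer with $(4\theta)^{L_j}\le R^{-j/2}$.

\begin{lemma}\label{lem:cap}
For all $x$ and $t$ we have $\norm{v_t(x)}\le\theta^t$. If $\norm{u_t(x)}\le\theta^t/8$, then $p_t(x)\le\theta^2/16$. For $t\le L_j$, a call of \textsc{Flag}$(x,t)$ takes time $\Ot(\tau R^{j/2+1/4})$. Moreover, $\theta^{-L_J}=o(\sqrt s)$.
\end{lemma}

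The damping $\omega_t$ may change irregularly with $t$, so we average it over time. Define diagonal matrices $D_j$ and walk matrices $K_j$ by
\[
D_j(x)=\prod_{i=1}^{j}\Big(1-\frac1{L_i}\sum_{t=1}^{L_i}p_t(x)\Big)^{a}
\qquad\text{and}\qquad K_j=WD_jW .
\]
A coin with bias exactly $D_j(x)$ can be flipped with $aj$ calls of \textsc{Flag} at random levels. The next lemma says that the walk $K_j$ has no traps smaller than $R^j$. Let $\ell=\lceil\log_2n\rceil+1$.

\begin{lemma}\label{lem:flat}
For all $x$ and $j$, we have $\norm{K_j^\ell e_x}\le3R^{-j/2}$.
\end{lemma}

\begin{proof}
Write $D=D_j$ and $L=L_j$. The inequality of arithmetic and geometric means gives $\omega_t(x)\ge(\theta/4)^{p_t(x)}\ge e^{-ap_t(x)}$. Hence
\begin{equation}\label{eq:geo}
D(x)^L\le\prod_{t=1}^L\omega_t(x).
\end{equation}
Let $H$ be a principal submatrix of $D^{1/2}WD^{1/2}$ of size at most $R^j$. We claim that its largest eigenvalue $\nu$ is at most $1/4$.

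Suppose $\nu>0$, and let $\psi\ge0$ be a corresponding unit eigenvector. On the support of $\psi$, the Markov chain with transition probabilities $H(x,y)\psi(y)/(\nu\psi(x))$ has stationary distribution $\psi^2$. Let $x_L,\dots,x_0$ be a stationary trajectory. A given trajectory has probability $\nu^{-L}\psi(x_L)\psi(x_0)\prod_tH(x_t,x_{t-1})$. Expanding $P_L$ over paths, and applying Jensen's inequality and \eqref{eq:geo}, we obtain
\[
\ip{\psi}{P_L\psi}
=\nu^L\,\E\prod_{t=1}^L\frac{\omega_t(x_t)}{\sqrt{D(x_t)D(x_{t-1})}}
\ge\nu^L\exp\Big(\sum_{x:\psi(x)>0}\psi(x)^2\ln\frac{\prod_t\omega_t(x)}{D(x)^L}\Big)\ge\nu^L .
\]
By Lemma~\ref{lem:cap}, the left side is at most $\norm{\psi}_1\theta^L\le R^{j/2}\theta^L\le4^{-L}$. This proves the claim.

Now let $K=D^{1/2}W^2D^{1/2}$. This matrix is symmetric and substochastic, and $K^2\preceq K\preceq D^{1/2}WD^{1/2}$. Take any $g\ge0$ with $\norm g_1\le1$. Write $g=g'+g''$, where $g'$ keeps the entries larger than $R^{-j}$. The support of $g'$ has size at most $R^j$, so the claim gives $\norm{Kg'}\le\norm{g'}/2$. Also $\norm{g''}^2\le R^{-j}$. Therefore
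\[
\norm{Kg}\le\norm g/2+R^{-j/2}.
\]
Iterating from $g=D^{1/2}We_x$ gives $\norm{K^{\ell-1}g}\le1/n+2R^{-j/2}$. The lemma follows because $K_j^\ell=WD^{1/2}K^{\ell-1}D^{1/2}W$.
\end{proof}

A single step of $K_J$ costs about $\sqrt s$, so we cannot afford $\sqrt s$ such steps. We use instead
\[
A=K_J^\ell K_{J-1}^\ell\cdots K_1^\ell ,
\]
in which the expensive steps come first and can be shared by many walks. Call a set $S$ \emph{quiet} if
\[
W(S,\ov S)\le\sigma|S|\qquad\text{and}\qquad\sum_{x\in S}p_t(x)\le\sigma|S|\quad\text{for all }1\le t\le L_J .
\]
Although the factors of $A$ do not commute, every quiet set can be recovered from $A$.

\begin{lemma}\label{lem:span}
If $S$ is quiet, there is a vector $g$ with $\norm g\le R\sqrt{|S|}$ and $\norm{Ag-\one_S}^2\le\eta_0|S|/2$.
\end{lemma}

\begin{proof}
We first show that every unit vector $f$ satisfies
\begin{equation}\label{eq:convex}
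\norm{A^{\top}f}\ge\norm{K_J^\ell f}^J .
\end{equation}
Let $\kappa=\norm{K_J^\ell f}^{1/\ell}$, and assume $\kappa>0$. For any $K\succeq0$ and any vector $z$, the ratios $\ip{z}{K^{i+1}z}/\ip{z}{K^iz}$ are non-decreasing in $i$, by Cauchy--Schwarz. It follows that $z=K_J^\ell f$ satisfies $\ip z{K_Jz}\ge\kappa\norm z^2$.

Suppose $\ip z{K_jz}\ge\kappa\norm z^2$. Then $\norm{K_jz}\ge\kappa\norm z$. By the monotonicity of the ratios, the supposed inequality also holds with $K_jz$ in place of $z$. It also holds with $K_{j-1}$ in place of $K_j$, since $D_{j-1}\ge D_j$ implies $K_{j-1}\succeq K_j$. Each remaining factor in $A^\top f=K_1^\ell\cdots K_J^\ell f$ therefore multiplies the norm by at least $\kappa$. This proves \eqref{eq:convex}.

Since $S$ is quiet,
\[
\ip{\one_S}{(I-K_J)\one_S}\le\sum_{y\in S}\big(1-D_J(y)W(y,S)^2\big)
\le\sum_{y\in S}(1-D_J(y))+2W(S,\ov S)\le(aJ+2)\sigma|S| .
\]
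Let $f_0$ be the projection of $\one_S$ onto the eigenvectors of $K_J$ with eigenvalue at least $1-\gamma^2/10$. Then $\norm{\one_S-f_0}^2\le10\gamma^{-2}(aJ+2)\sigma|S|\le0.3\eta_0|S|$. Let $f_1$ be the projection of $f_0$ onto the eigenvectors of $AA^\top$ with eigenvalue below $R^{-2}$. By \eqref{eq:convex}, we have $\norm{K_J^\ell f_1}\le R^{-1/J}\norm{f_1}\le n^{-\gamma^2}\norm{f_1}$. Thus
\[
\norm{f_1}^2=\ip{f_1}{f_0}\le\norm{K_J^\ell f_1}\,(1-\gamma^2/10)^{-\ell}\norm{f_0}\le n^{-\gamma^2/2}\norm{f_1}\sqrt{|S|},
\]
and so $\norm{f_1}=o(\sqrt{|S|})$. Finally, $f_0-f_1=Ag$ for some $g$ with $\norm g\le R\norm{f_0}$.
\end{proof}

We obtain explicit coordinates by comparing the rows of $A$ with those of a few sampled vertices. We say that a map $F\colon V\to[0,1]^r$ \emph{represents $S$ on $U$} if some vector $c$ with $\norm c\le1$ satisfies
\[
\sum_{x\in U}\big(\ip c{F(x)}-\one_S(x)\big)^2\le\eta_0|S| .
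\]

\begin{lemma}\label{lem:embed}
Let $|U|\le3R^5s$ and $r=\lceil R^{17}\rceil$. From $r$ independent uniform vertices of $U$, we can define a random map $F\colon V\to[0,1]^r$ which can be evaluated at any vertex in time $\tau\sqrt s\,R^{O(1)}$. For each quiet set $S$ with $s\le|S|\le Rs$, it represents $S$ on $U$ with probability $1-o(1)$.
\end{lemma}

We round this embedding with sweep cuts. The sums we need are estimated from \emph{random pairs} $(x,y)$, where $x$ is uniform in $V$ and $y\sim W(x,\cdot)$. Suppose $|U|\le3R^5s$, and $\phi\colon V^2\to[-1,1]$ vanishes when $x\notin U$. By Bernstein's inequality, $O((n/s)R^5\zeta^{-2}\log n)$ random pairs determine $\sum_{x,y}W(x,y)\phi(x,y)$ to within $\zeta s$ with high probability, for any $\zeta\le1$.

\begin{lemma}\label{lem:peel}
Let $U$ and $F$ be as in Lemma~\ref{lem:embed}, and let $X\subseteq U$. There is a procedure \textsc{Peel}$(X)$ which draws $(n/s)R^{O(1)}$ random pairs and partitions $X$ into sets $B$ and $C$. It uses only the pairs with $x\in U$, and beyond evaluating $F$ and membership in $X$ on them it takes time $R^{O(1)}$. The side of a vertex $x\in X$ can be computed from $F(x)$ in time $R^{O(1)}$. If $|X|\ge s/2$, then with high probability:
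\begin{enumerate}
\item[(a)] $|B|\le3|X|/4$ and $W(B,C)\le|B|/100$;
\item[(b)] if $|B|<|X|/4$, then $\min\{|C\cap S|,|C\setminus S|\}\le\beta|S|$ for every quiet set $S$ with $|S|\ge s$ which $F$ represents on $U$.
\end{enumerate}
\end{lemma}

\subsection{The Sublinear Spectral Clustering Algorithm}
We now state the main result. The oracle is given in Algorithm~\ref{alg:oracle}, and does not need to know $\eps$ or the number of clusters.

\begin{theorem}\label{thm:main}
For every $\delta\in(0,1/2)$ there is a constant $c_\delta>0$ with the following property. Given any regular graph $G$, a number $\lambda\in(0,1]$ and sizes $n^\delta\le s_0\le s_1\le n$, Algorithm~\ref{alg:oracle} is a clustering oracle with
\[
\text{preprocessing time }\ \frac{n^{1+\delta}}{\lambda\sqrt{s_0}}
\qquad\text{and query time }\ \frac{n^{\delta}\sqrt{s_1}}{\lambda}.
\]
Let $S$ be any $(\lambda,\eps)$-cluster with $\eps\le c_\delta\lambda$ and $s_0\le|S|\le s_1$. With high probability, one part $\widehat S$ of the oracle's partition satisfies $|\widehat S\,\triangle\,S|\le\delta|S|$ and
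\[
|S\setminus\widehat S|=O\Big(\frac\eps\lambda+2^{-\sqrt{\log n}}\Big)\,|S| .
\]
\end{theorem}

\begin{remark}
By a union bound, the clusters in any fixed disjoint family are recovered simultaneously, and they receive distinct labels. In particular, suppose that $\lambda_{k+1}/\rho(k)$ exceeds a constant and that the parts $S_i$ of an optimal partition have sizes in $[s_0,s_1]$. With $\lambda=\lambda_{k+1}/2$, Lemma~\ref{lem:gap} gives
\[
\sum_{i=1}^k|\widehat S_i\,\triangle\,S_i|\le2\sum_{i=1}^k|S_i\setminus\widehat S_i|=O\big(\rho(k)/\lambda_{k+1}+o(1)\big)\,n .
\]
Up to the $o(1)$ term, this is the rate proved in~\cite{ms} for classical spectral clustering with balanced clusters.
\end{remark}

\begin{remark}
With $s_0=n/k$, preprocessing takes time $n^\delta\sqrt{nk}/\lambda$. One may always take $s_1=n$. For balanced clusters one may take $s_1=O(n/k)$, and the query time then decreases with $k$, as in~\cite{kkw}.
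\end{remark}

In this subsection we set $\tau=\lceil(2/\lambda)\ln(4/\eta)\rceil=O(1/\lambda)$ and $W=M^\tau$. The algorithm uses three further operations.

\paragraph{Regions.}
A \emph{sketch} of $x$ at scale $s$ lists the endpoints of $\lceil R^2\sqrt s\,\rceil$ independent $W$-walks from $x$. The length of each walk is uniform in $\{0,\dots,\lceil100\ln n\rceil\}$. Every vertex has its own sketch. We draw $\lceil n/s\rceil$ uniform \emph{seeds}, give each a new sketch, and store these sketches in a dictionary indexed by endpoint. A \emph{collision} of $x$ is a pair consisting of a walk of $x$ and a walk of a seed with the same endpoint. The \emph{region} of a seed consists of the vertices which collide with it and have at most $R^5$ collisions in total. A vertex lies in at most $R^5$ regions, which can be listed in time $\tau\sqrt s\,R^{O(1)}$.

\paragraph{Votes.}
To define $\Vote_p(X)$, every vertex $x$ draws $q$ independent samples from $W(x,\cdot)$. It belongs to $\Vote_p(X)$ if at least $pq$ of them lie in $X$. Each use of $\Vote$ has its own samples, except as stated next.

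\paragraph{Cleaning.}
We set $\Clean(T)=T'\cap T''$, where $T'$ and $T''$ are obtained from $T$ as follows. For $T'$ we apply $\Vote_{1/2}$ repeatedly, for a sufficiently large multiple of $\log R$ rounds. For $T''$ we perform $\lceil\sqrt{\log n}\,\rceil$ rounds of growth. In each of them, a vertex $x$ is added if at least $70\%$ of $\Theta(\log n)$ samples from $W(x,\cdot)$ lie in the current set. The samples are independent between rounds, but \emph{the same samples are used for every $T$}.

\begin{algorithm}[ht]
\caption{\textsc{SublinearSpectralCluster}$(G,\lambda,s_0,s_1)$}\label{alg:oracle}
\smallskip
\textbf{Preprocessing.} For each scale $s=2^is_0\le s_1$, repeat the following $\Theta(\log n)$ times independently. All sets are stored implicitly, by their membership rules.
\begin{enumerate}
\item Draw the seeds. Keep the regions whose estimated size lies in $[s/2,2R^5s]$.
\item For each kept region $U$, construct $F$ by Lemma~\ref{lem:embed}, and build a binary tree of subsets of $U$ with root $U$ and depth $\lceil60\ln R\rceil$. At a node $X$, let $(B,C)=\textsc{Peel}(X)$. The \emph{candidate} of $X$ is $U\cap\Vote_{1/2}(C)$. The children of $X$ are
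\[
U\cap\Vote_{0.9}\big(X\cap\Vote_{1/3}(Y)\big)\qquad\text{for }Y=B\text{ and }Y=C.
\]
\item For each candidate $T$, estimate $|T|$ and $W(T,\ov T)$ to within $\beta s$. Keep $T$ if the first estimate is at least $s/2$ and the second is at most $20\beta s$.
\end{enumerate}
Sort all kept candidates, from all scales, by increasing estimated size.

\smallskip
\textbf{Query.} The label of $x$ is the first kept candidate $T$ with $x\in\Clean(T)$, or $\bot$ if there is none.
\smallskip
\end{algorithm}

For the rest of this subsection, fix a cluster $S$ as in Theorem~\ref{thm:main}, and let $s$ be the scale with $s\le|S|<2s$. If $c_\delta$ is small enough, Lemma~\ref{lem:mix} gives
\begin{equation}\label{eq:mixed}
W(S,\ov S)\le\eta|S|\qquad\text{and}\qquad\sum_{x\in S}\norm{Wf(x)-f_S}^2\le\eta|S|
\end{equation}
for every $f$ from $V$ to a unit ball. For $Y\subseteq S$ with $|Y|=\alpha|S|$, taking $f=\one_Y$ and applying Cauchy--Schwarz gives
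\begin{equation}\label{eq:cut}
W(Y,S\setminus Y)\ge\big(\alpha(1-\alpha)-\sqrt\eta\big)|S| .
\end{equation}

\begin{lemma}\label{lem:quiet}
The cluster $S$ is quiet at scale $s$.
\end{lemma}

\begin{proof}
Let $1\le t\le L_J$ and $f=v_{t-1}/\theta^{t-1}$. By Lemma~\ref{lem:cap}, $f$ takes values in the unit ball. Since $P_{t-1}$ has norm at most $1$, we have $\norm{f_S}\le\theta^{-L_J}|S|^{-1/2}=o(1)$. Hence $\norm{u_t(x)}>\theta^t/8$ implies $\norm{Wf(x)-f_S}\ge\theta/16$. By \eqref{eq:mixed}, this holds for at most $256\eta\theta^{-2}|S|$ vertices of $S$. Lemma~\ref{lem:cap} now gives $\sum_{x\in S}p_t(x)\le(256\eta\theta^{-2}+\theta^2/16)|S|\le\sigma|S|$.
\end{proof}

The next three lemmas follow $S$ through the algorithm.

\begin{lemma}\label{lem:region}
In each repetition at scale $s$, with probability at least $1/2$ some region $U$ satisfies $|S\setminus U|\le\beta|S|$ and $|U|\le R^5s$.
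\end{lemma}

\begin{lemma}\label{lem:tree}
Suppose that $U$ is as in Lemma~\ref{lem:region} and that $F$ represents $S$ on $U$. With high probability, some candidate $T$ in the tree of $U$ satisfies $|T\,\triangle\,S|\le5\beta|S|$.
\end{lemma}

\begin{lemma}\label{lem:clean}
Let $T^*$ be a set with $|S\setminus T^*|\le100\beta|S|$. Let $\mathcal T$ be a family of sets such that $|T\cap S|\le100\beta|S|$ for each $T\in\mathcal T$, and every vertex lies in at most $R^{O(1)}$ of them. Suppose $T^*$ and $\mathcal T$ are independent of the samples used in cleaning. Then, with high probability, $|\Clean(T^*)\setminus T^*|\le5W(T^*,\ov{T^*})$, and all but $O(\eps/\lambda+2^{-\sqrt{\log n}})|S|$ vertices of $S$ lie in
\[
\Clean(T^*)\setminus\bigcup_{T\in\mathcal T}\Clean(T).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
With high probability all estimates are accurate, and every kept region has size between $s/4$ and $3R^5s$ at its scale $s$. By Lemmas~\ref{lem:embed} and~\ref{lem:quiet}--\ref{lem:tree}, each repetition at the scale of $S$ produces a candidate $T_S$ with $|T_S\,\triangle\,S|\le5\beta|S|$ with probability at least $1/3$. With high probability, some repetition does so. Moving one vertex changes a cut of $W$ by at most $1$, so $W(T_S,\ov{T_S})\le(\eta+5\beta)|S|\le12\beta s$. Hence $T_S$ is kept, and its estimated size is at most $(1+6\beta)|S|$.

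Let $T$ be a kept candidate which is not later than $T_S$ in the order. Its estimated size is at least half of its own scale, so step 3 guarantees that
\[
|T|\le(1+2\beta)(1+6\beta)|S|\le(1+9\beta)|S|
\qquad\text{and}\qquad W(T,\ov T)\le43\beta|S| .
\]
Applying \eqref{eq:cut} to $T\cap S$ shows that either $|T\cap S|\le100\beta|S|$ or $|S\setminus T|\le100\beta|S|$. Let $T^*$ be the first candidate of the second kind. It exists because $T_S$ is of that kind. Let $\mathcal T$ consist of the candidates before $T^*$, and let $\widehat S$ be the set of vertices with label $T^*$.

Each vertex lies in $R^{O(1)}$ regions in total, and each region contains $R^{O(1)}$ candidates. Lemma~\ref{lem:clean} therefore applies and gives the bound on $|S\setminus\widehat S|$. It also gives
\[
|\widehat S\setminus S|\le|T^*\setminus S|+5W(T^*,\ov{T^*})\le(109+215)\beta|S|\le\delta|S|/2 .
\]
For $c_\delta$ small enough, these two bounds imply $|\widehat S\,\triangle\,S|\le\delta|S|$.

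It remains to bound the running time. Membership in a tree node is decided by at most $q^2+q$ membership tests in its parent, together with $O(q^2)$ evaluations of $F$ and one test of membership in $U$. The depth is $O(\log R)$. All candidates at scale $s$ which contain a given vertex can thus be listed in time $\tau\sqrt s\,R^{O(1)}$.

Whether $x\in\Clean(T)$ depends only on the membership in $T$ of $R^{O(1)}+(\log n)^{O(\sqrt{\log n})}=R^{O(1)}$ vertices. These vertices do not depend on $T$, and the answer is negative if $T$ contains none of them. A query therefore takes time $\tau\sqrt{s_1}\,R^{O(1)}$.

In preprocessing we treat the regions of one repetition in parallel. There are $R^{O(1)}$ rounds of sampling. Each draws $(n/s)R^{O(1)}$ new random pairs $(x,y)$, and passes each pair to the regions which contain $x$. The same device supplies the uniform vertices for Lemma~\ref{lem:embed}. The cost at scale $s$ is $(n/s)\cdot\tau\sqrt s\,R^{O(1)}$, and both time bounds follow from the choice of $\gamma$.
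\end{proof}

\subsection{Cheeger's Inequality in Sublinear Time}
The embedding is also useful when the graph has no clusters with an inner spectral gap.

\begin{theorem}\label{thm:cheeger}
For all $\delta\in(0,1/2)$ and $b\in(0,1/2]$ there are constants $b'>0$ and $C_0$, and an algorithm with the following property. Given any regular graph and $\eps\in(0,1]$, it runs in time $n^{1/2+\delta}/\eps$, and with probability $1-o(1)$ it
\begin{itemize}
\item accepts if some set $S$ with $bn\le|S|\le n/2$ has $\Phi(S)\le\eps$;
\item rejects if every set $S$ with $b'n\le|S|\le n/2$ has $\Phi(S)>C_0\sqrt\eps$.
\end{itemize}
\end{theorem}

\begin{remark}
This is the decision version of the guarantee which Orecchia et al.~\cite{osv} obtain in nearly-linear time. It gives a tolerant form of expansion testing, since a graph of conductance $\varphi\geq 2C_0\sqrt\eps$ is still rejected after a sufficiently small constant times $\varphi dn$ of its edges are changed. The exponent cannot be lowered to $1/2$: Chiplunkar et al.~\cite{ckkmp} show that $n^{1/2+\Omega(\eps)}$ queries are needed even to distinguish an expander from a graph with a balanced cut of conductance $\eps$.
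\end{remark}

\begin{lemma}\label{lem:round}
Let $f$ map $V$ to a Euclidean unit ball, and let $g=M^\tau f$ with $\tau\ge1$. If the average of $\norm{g(x)-g(y)}$ over all pairs of vertices is $\Omega(1)$, then some set of size between $\Omega(n)$ and $n/2$ has conductance $O(\tau^{-1/2})$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:cheeger}]
Choose $\theta\le b$, and allow constants to depend on $b$. If $\eps>\sigma$ we accept, since the second case is impossible for large $C_0$. Otherwise we apply Section~\ref{sec:embed} with $\tau=\lfloor\sigma/\eps\rfloor$, $s=bn$ and $U=V$, and perform two tests.
\begin{enumerate}
\item For each $t\le L_J$, estimate $\frac1n\sum_xp_t(x)$ to within $\sigma b/8$ by calling \textsc{Flag} at uniform vertices. Accept if some estimate exceeds $\sigma b/2$.
\item Compute $(B,C)=\textsc{Peel}(V)$, and estimate $|B|$ to within $bn/12$. Accept if the estimate is at least $bn/3$. Otherwise reject.
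\end{enumerate}
The running time is $\tau\sqrt n\,R^{O(1)}$.

Suppose that $bn\le|S|\le n/2$ and $\Phi(S)\le\eps$. Then $W(S,\ov S)\le\sigma|S|$. If the first test does not accept, then $S$ is quiet, and with probability $1-o(1)$ it is represented by $F$. By Lemma~\ref{lem:peel}, either $|B|\ge n/4$, or $B$ contains all but $\beta|S|$ vertices of $S$ or of $\ov S$. In each case $|B|\ge bn/2$, and we accept.

Conversely, suppose that the first test accepts at level $t$. By Lemma~\ref{lem:cap}, at least $(3\sigma b/8-\theta^2/16)n\ge\sigma bn/4$ vertices have $\norm{u_t(x)}>\theta^t/8$. Let $f=v_{t-1}/\theta^{t-1}$ and $g=Wf$. These vertices have $\norm{g(x)}>\theta/8$, while the mean of $g$ has norm at most $\theta^{-L_J}n^{-1/2}=o(1)$. Thus Lemma~\ref{lem:round} applies.

If the second test accepts, then $bn/4\le|B|\le3n/4$ and $W(B,C)\le|B|/100$. The function $g=W\one_B$ has mean at least $0.99$ on $B$ and at most $0.03$ on $C$, so Lemma~\ref{lem:round} applies again. In both cases some set of size between $\Omega(n)$ and $n/2$ has conductance $O(\sqrt\eps)$. This determines $b'$ and $C_0$.
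\end{proof}

\section{Conclusion}
We have shown that a constant gap between the inner and outer connectivity of a set is enough to recover it in sublinear time, regardless of the rest of the graph. The same damped power method detects sparse balanced cuts with the guarantee of Cheeger's inequality.

The results are asymptotic, and we have not evaluated the algorithm experimentally. Our constant $c_\delta$ is exponentially small in $1/\delta$, whereas a linear dependence is known when the whole graph is clusterable~\cite{gklms,kkw}. It would be interesting to achieve that dependence in general graphs, and to reduce the number of extra vertices in $\widehat S$ from $\delta|S|$ to $O(\eps/\lambda)|S|$.

\appendix
\section{Omitted detail from Section 2}

\begin{proof}[Proof of Lemma~\ref{lem:gap}]
Let $S_1,\dots,S_k$ be the partition and let $\eps=\rho(k)$. Every $g$ in the span of the vectors $\one_{S_i}$ has $\ip g{Ng}\le2\eps\norm g^2$. Let $z$ be a unit vector supported on $S_i$ whose entries sum to zero. It is orthogonal to this span. By the triangle and Cauchy--Schwarz inequalities, the Rayleigh quotient of $N$ on the span of $z,\one_{S_1},\dots,\one_{S_k}$ is at most $\ip z{Nz}+2\eps$. This span has dimension $k+1$, so $\ip z{Nz}\ge\lambda_{k+1}-2\eps$.

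Apply this bound to each coordinate of $f-f_{S_i}$, extended by zero, and sum. The edges leaving $S_i$ contribute at most $4\eps|S_i|$, because $\norm{f(x)-f_{S_i}}\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Let $M_S$ be the walk on $S$ which follows $M$, but stays in place whenever it attempts to leave $S$. It is symmetric, stochastic and positive semi-definite. Let $\pi(x)$ be the probability that it makes such an attempt within $\tau$ steps from $x$. By stationarity, $\sum_{x\in S}\pi(x)\le\eps\tau|S|/2$. The two walks can be coupled until the first attempt. This proves the first bound, and also gives
\[
\sum_{x\in S}\norm{M^\tau f(x)-M_S^\tau f(x)}^2\le4\sum_{x\in S}\pi(x)\le2\eps\tau|S| .
\]
Each $g=M_S^if$ takes values in the unit ball and has mean $f_S$. Since $M_S^2\preceq M_S$,
\[
\Var_S(M_Sg)\le\Var_S(g)-\frac1{2d}\sum_{\{x,y\}\subseteq S}w(x,y)\norm{g(x)-g(y)}^2\le(1-\lambda/2)\Var_S(g)+2\eps|S| .
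\]
Hence $\Var_S(M_S^\tau f)\le e^{-\lambda\tau/2}\Var_S(f)+4\eps|S|/\lambda$. We combine the two estimates using $\norm{y+z}^2\le2\norm y^2+2\norm z^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:grain}]
For (a), the right sides of the defining inequalities are linear in each mean, so $(Y_x)$ has grain $g$. The second moment matrix of the average $\ov Y_x$ is entrywise at most $u_xu_x^\top+\frac1h\E Y_xY_x^\top$. Therefore
\begin{align*}
\E\ip{\ov Y_x}z^2&\le\ip{u_x}z^2+\tfrac1h\E\ip{Y_x}z^2\le(\norm{u_x}+g/h)\norm z\ip{u_x}z,\\
\E\ip{\ov Y_x}{\ov Y'_y}^2&\le\ip{u_x}{u_y}^2+\tfrac1h\E\ip{Y_x}{u_y}^2+\tfrac1h\E\ip{u_x}{Y_y}^2+\tfrac1{h^2}\E\ip{Y_x}{Y'_y}^2\\
&\le(\norm{u_x}+g/h)(\norm{u_y}+g/h)\ip{u_x}{u_y}.
\end{align*}
For (b), the mean is multiplied by $\E\xi_x$ and the second moment matrix by $\E\xi_x^2$.
\end{proof}

\section{Omitted detail from Section~\ref{sec:analysis}}

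\begin{proof}[Proof of Lemma~\ref{lem:cap}]
We show by induction that \textsc{DampedPower}$(\cdot,t)$ has grain $\theta^t$, which implies $\norm{v_t(x)}\le\theta^t$. This holds for $t=0$. For $t\ge1$, write $\mu=\norm{u_t(x)}$, so that $\mu\le\theta^{t-1}$. By Lemma~\ref{lem:grain}(a), the grain of \textsc{Average}$(\cdot,t)$ at $x$ is at most $\mu+\theta^t/100$. Each inner product $Z$ computed by \textsc{Flag} thus has
\[
\E Z=\mu^2\qquad\text{and}\qquad\E Z^2\le(\mu+\theta^t/100)^2\mu^2 .
\]
If $\mu\le\theta^t/8$, then $\Pr[Z>\theta^{2t}/8]\le1/8$ by Markov's inequality. If $\mu\ge\theta^t/2$, then $\Pr[Z\le\theta^{2t}/8]\le\Pr[Z\le\mu^2/2]\le4(1.02^2-1)<1/4$ by Chebyshev's inequality. In either case, Hoeffding's inequality shows that the median is on the wrong side of the threshold with probability at most $e^{-2a}\le\theta^2/16$. This gives the claim about $p_t(x)$.

We now apply Lemma~\ref{lem:grain}(b). If $\mu<\theta^t/2$, the grain of \textsc{Average} is at most $\theta^t$, and $\E\xi^2/\E\xi\le1$. Otherwise the grain is at most $2\theta^{t-1}$, while $\E\xi^2\le\theta^2/8$ and $\E\xi\ge\theta/4$. In both cases the new grain is at most $\theta^t$.

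Each level makes at most $C_1a/\theta$ calls to the level below, where $C_1\geq 1$ is an absolute constant. A call at level $t\le L_j$ therefore takes time $\Ot(\tau(C_1a/\theta)^{L_j})$. We have $(4\theta)^{-L_j}=O(R^{j/2})$ and $L_j\le1+\ln n/(2\ln(1/4\theta))$. For $\theta$ small enough, it follows that $(4C_1a)^{L_j}=O(R^{1/4})$. This gives the running time. It also gives $\theta^{-L_J}=O(R^{J/2+1/4})=O(R^{-1/4}\sqrt s)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
Let $\Gamma=AA^\top$. By Lemma~\ref{lem:flat}, the rows of $K_j^\ell\cdots K_1^\ell$ have norm at most $3R^{-j/2}$. In particular $0\le\Gamma(x,y)\le9R^{-J}\le9R^2/s$.

\emph{Estimating $\Gamma$.} We sample row $x$ of $K_j^\ell\cdots K_1^\ell$ recursively. For $j=0$ we return $e_x$. Otherwise we run $h=\lceil4\sqrt R\,\rceil$ independent walks of $\ell$ steps of $K_j$ from $x$. Each surviving walk samples a row at stage $j-1$ from its endpoint, and we return the sum divided by $h$. By Lemma~\ref{lem:grain}(a) and induction, stage $j$ has grain $4R^{-j/2}$.

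One sample of a row of $A$ uses $O(R^{(J-j+1)/2})$ walks at stage $j$, and each costs $\Ot(\tau R^{j/2+1/4})$ by Lemma~\ref{lem:cap}. The total is $\Ot(\tau\sqrt s\,R^{1/4})$. The inner product $Z$ of independent samples of rows $x$ and $y$ has mean $\Gamma(x,y)$, and $\E Z^2\le144R^4/s^2$. Thus a median of means of $O(r^2\log n)$ copies estimates $s\Gamma(x,y)/(9R^2)$ to within $1/r$ with high probability.

Let $z_1,\dots,z_r$ be the given vertices. We define $F_i(x)$ to be this estimate for the pair $(x,z_i)$, clipped to $[0,1]$ and computed with random bits attached to $x$.

\emph{Representing $S$.} Let $A_U$ consist of the rows of $A$ indexed by $U$, and let $g$ be given by Lemma~\ref{lem:span}. Delete from $g$ its components along right singular vectors of $A_U$ with singular value below $R^{-2}$, including the kernel. This changes $A_Ug$ by at most $\sqrt{|S|}/R$. What remains of $g$ equals $A_U^\top y$ for some $y\in\mathbb R^U$ with $\norm y\le R^3\sqrt{|S|}$. Define
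\[
c_i=\frac{9R^2|U|}{sr}\,y(z_i)\qquad\text{and}\qquad
f(x)=\frac{|U|}r\sum_{i=1}^ry(z_i)\Gamma(x,z_i)\quad(x\in U).
\]
Then $\E f=A_UA_U^\top y$. Since $\norm{\Gamma e_z}^2\le\Gamma(z,z)\le9R^2/s$, we have
\[
\E\norm{f-\E f}^2\le\frac{|U|}r\norm y^2\frac{9R^2}s\le\frac{27R^{13}}r|S|
\qquad\text{and}\qquad
\E\norm c^2=\frac{81R^4|U|\norm y^2}{s^2r}\le\frac{243R^{16}}r .
\]
With probability $1-o(1)$, therefore, $\norm c\le1$ and $\norm{f-\E f}^2=o(|S|)$. In that case $|\ip c{F(x)}-f(x)|\le\norm c_1/r\le r^{-1/2}$ for all $x\in U$, and $|U|/r=o(s)$. Hence $\ip c{F(\cdot)}$ is within distance $o(\sqrt{|S|})$ of $Ag$ on $U$, and the lemma follows from Lemma~\ref{lem:span}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:peel}]
For a real function $f$, let $\mathcal E_C(f)=\sum_{\{x,y\}\subseteq C}W(x,y)(f(x)-f(y))^2$. We start with $B=\emptyset$ and $C=X$, and repeat the following with new samples each time.

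First we estimate $|B|/|X|$ to within $0.05$, and stop if the estimate is at least $0.3$. Next we consider the quadratic form
\[
c\longmapsto\Var_C(f)-10^5\,\mathcal E_C(f),\qquad\text{where }f=\ip c{F(\cdot)} .
\]
We estimate its matrix to within $s/(5R)$ in operator norm, and compute an approximate top eigenvector. Either we conclude that the form is at most $s/R$ on the unit ball, and stop, or we obtain a unit vector $c$ on which it is at least $s/(2R)$.

In the second case, let $\mu$ be a median of $f$ on $C$, and consider $(f-\mu)_+$ and $(\mu-f)_+$ as functions on $C$. Their squared norms sum to at least $\Var_C(f)$, and their energies sum to at most $\mathcal E_C(f)$. One of them, say $g$, therefore satisfies $\norm g^2-10^5\mathcal E_C(g)\ge s/(4R)$. For $t\ge0$, the set $Y_t=\{x\in C:g(x)^2>t\}$ has size at most $|C|/2$, and it is empty for $t\ge4r$. By Cauchy--Schwarz,
\[
\int_0^{4r}\Big(\frac{|Y_t|}{100}-W(Y_t,C\setminus Y_t)\Big)\,dt\ge\frac{\norm g^2}{100}-\sqrt{2\mathcal E_C(g)}\,\norm g\ge\frac{\norm g^2}{200}\ge\frac s{800R}.
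\]
For some $t$ the integrand is thus at least $3\zeta s$, where $\zeta=1/(9600Rr)$.

There are $O(n)$ sets of the form $\{x\in C:\pm f(x)>z\}$. One batch of random pairs estimates the size and the integrand of all of them to within $\zeta s$. By sweeping over the sampled values of $f$, we find such a set $Y$ with $|Y|\le0.6|C|$ and $|Y|/100-W(Y,C\setminus Y)\ge\zeta s$. We move $Y$ from $C$ to $B$. Since $|Y|\ge\zeta s$, there are at most $3R^5/\zeta=R^{O(1)}$ iterations, and we stop after that many in any case. The set $B$ is described by a list of linear thresholds in $F(x)$.

Before the last move we have $|B|\le0.35|X|$, so at the end $|B|\le0.74|X|$. Summing over the moves gives $W(B,C)\le|B|/100$. This proves (a).

If $|B|<|X|/4$ at the end, then the quadratic form is at most $s/R$ on the unit ball. Let $f=\ip c{F(\cdot)}$ represent $S$. Since $I-W\preceq I$, every function $z$ on $C$ has $\mathcal E_C(z)\le\norm z^2$. Hence $\mathcal E_C(f)\le2(\sigma+\eta_0)|S|\le4\eta_0|S|$, and
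\[
\tfrac12\min\{|C\cap S|,|C\setminus S|\}\le\Var_C(\one_S)\le2\Var_C(f)+2\eta_0|S|\le(8\cdot10^5+2)\eta_0|S|+\frac{2s}R\le\frac\beta2|S| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:region}]
We first find an expander inside $S$. Let $Y$ be a largest subset of $S$ with $|Y|\le0.6|S|$ and $W(Y,S\setminus Y)\le|Y|/5$. By \eqref{eq:cut}, $|Y|\le5\sqrt\eta|S|$. Let $S'=S\setminus Y$. Every $X\subseteq S'$ with $|X|\le|S'|/2$ has $W(X,S'\setminus X)\ge|X|/5$, since otherwise it could be added to $Y$.

Let $Q$ be the walk on $S'$ which follows $W$, but stays in place when it attempts to leave $S'$. We call such a step \emph{blocked}. The matrix $Q$ is positive semi-definite, and has spectral gap at least $1/50$ by Cheeger's inequality. For $t=\lceil100\ln n\rceil$, all entries of $Q^t$ are therefore at least $3/(4|S'|)$.

From a uniform start, each step is blocked with probability at most $(\eta+5\sqrt\eta)|S|/|S'|\le7\sqrt\eta$. More than $\eta^{1/4}t$ steps are thus blocked with probability at most $7\eta^{1/4}$. For all but $28\eta^{1/4}|S|^2$ pairs $x,y\in S'$, such trajectories contribute at most $1/(4|S'|)$ to $Q^t(x,y)$. Deleting the blocked steps from the other trajectories, we find that these pairs satisfy
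\[
\sum_{i\le\eta^{1/4}t}\binom tiW^{t-i}(x,y)\ge\frac1{2|S'|}\ge\frac1{4s}.
\]
Let $\pi_x=\frac1{t+1}\sum_{i=0}^tW^i(x,\cdot)$ be the distribution of one entry of a sketch of $x$. For $\eta$ small enough in terms of $\gamma$, the left side is at most $\sqrt R\,\pi_x(y)$. Hence $\pi_x(y)\ge1/(Rs)$ for all but $(10\sqrt\eta+28\eta^{1/4})|S|^2$ pairs $x,y\in S$. Call $x\in S$ \emph{typical} if this bound holds for at least three quarters of all $y\in S$. At most $\beta|S|/2$ vertices of $S$ are not typical.

For two typical vertices, the bound holds for both on a common set $Z\subseteq S$ with $|Z|\ge s/2$. Each of their walks can be generated so that, with probability $1/(2R)$, its endpoint is uniform in $Z$. With probability $1-o(1)$, each sketch then contains at least $R\sqrt s/4$ independent uniform elements of $Z$. Since $|Z|\le2s$, the two sketches intersect with probability $1-o(1)$.

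With probability at least $1-e^{-0.9}>0.59$, some seed is a typical vertex of $S$. Let $z$ be the first such seed. Given the seeds, the expected number of typical vertices which do not collide with $z$ is $o(s)$. Let $m=\lceil R^2\sqrt s\,\rceil$. The expected number of vertices which collide with $z$ is at most $m^2\sum_x\ip{\pi_x}{\pi_z}=m^2\le4R^4s$.

Finally, without conditioning on the seeds, every walk of a seed ends at a uniform vertex. Each vertex therefore has at most $\lceil n/s\rceil m^2/n\le8R^4$ collisions in expectation. The expected number of vertices of $S$ with more than $R^5$ collisions is thus $o(s)$. Markov's inequality, applied to these three counts, completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tree}]
We use two facts about votes on a fixed set $Y$. First, $\Pr[x\in\Vote_p(Y)]\le W(x,Y)/p$ by Markov's inequality. Second, with high probability,
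\begin{equation}\label{eq:vote}
|Y\cap S|\ge(p+0.05)|S|\quad\Longrightarrow\quad|S\setminus\Vote_p(Y)|\le\beta|S| .
\end{equation}
Indeed, by \eqref{eq:mixed}, all but $1600\eta|S|$ vertices of $S$ then have $W(x,Y)\ge p+1/40$. Each of these is omitted independently with probability at most $e^{-q/800}\le\beta/4$.

Call a node $X$ \emph{good} if $|S\setminus X|\le2\beta|S|$. The root is good, and good nodes have size at least $s/2$. We show that a good node $X$ either has the required candidate, or has a good child of size at most $0.9|X|$. Since $0.9^{60\ln R}R^5s<s/2$, this proves the lemma.

Suppose that some $Y\in\{B,C\}$ has $|Y|\le3|X|/4$ and $|Y\cap S|\ge0.4|S|$. Let $Y'=X\cap\Vote_{1/3}(Y)$. By \eqref{eq:vote}, $|S\setminus Y'|\le3\beta|S|$. The expected size of $Y'$ is at most $|Y|+3W(B,C)\le0.7725|X|$, so $|Y'|\le0.79|X|$ with high probability. By \eqref{eq:vote} again, the child $U\cap\Vote_{0.9}(Y')$ is good. Its expected size is at most $|Y'|/0.9$, so its size is at most $0.9|X|$ with high probability.

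Otherwise $|B\cap S|<0.4|S|$, by Lemma~\ref{lem:peel}(a). Then $|C\cap S|\ge0.55|S|$, and hence $|C|>3|X|/4$. Lemma~\ref{lem:peel}(b) gives $|C\setminus S|\le\beta|S|$. By \eqref{eq:vote}, the candidate $T=U\cap\Vote_{1/2}(C)$ has $|S\setminus T|\le2\beta|S|$. The expected size of $T\setminus S$ is at most $2W(\ov S,C)\le2(\beta+\eta)|S|$. Thus $|T\setminus S|\le3\beta|S|$ with high probability.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:clean}]
Let $Y\subseteq S$ with $|Y|\le\alpha|S|$ and $\alpha\le10^{-3}$. Lemma~\ref{lem:mix}, applied to the indicator of $Y\cup\ov S$, gives
\begin{equation}\label{eq:contract}
\sum_{x\in S}W(x,Y\cup\ov S)^2\le\big(2\alpha^2+\eta\alpha+O(\eps/\lambda)\big)|S|\le\big(\alpha/100+O(\eps/\lambda)\big)|S| .
\end{equation}

\emph{The voting rounds.} For one round, let $\Psi(Y)=S\cap\Vote_{1/2}(Y\cup\ov S)$. Since the samples are shared, $\Psi$ is monotone, and every set $X$ satisfies
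\[
S\cap\Vote_{1/2}(X)\subseteq\Psi(S\cap X)\qquad\text{and}\qquad S\setminus\Vote_{1/2}(X)\subseteq\Psi(S\setminus X).
\]
Counting pairs of successes shows that $\Pr[\mathrm{Bin}(q,p)\ge q/2]\le5p^2$. By \eqref{eq:contract}, with high probability $|\Psi(Y)|\le(\alpha/4+O(\eps/\lambda+1/R))|S|$.

Consider the sets $S\setminus T^*$ and $S\cap T$ for $T\in\mathcal T$. Each has size at most $|S|/2000$, and their sizes sum to at most $R^{O(1)}|S|$. We can therefore group them greedily into $R^{O(1)}$ unions, each of size at most $|S|/1000$. In every round, apply $\Psi$ to each union, and then merge the resulting sets in pairs. The number of sets is halved, rounding up. The bound $\alpha$ on their relative size becomes $\alpha/2+O(\eps/\lambda+1/R)$, which stays below $10^{-3}$ for small $c_\delta$.

After $O(\log R)$ rounds, a single set of size $O(\eps/\lambda+1/R)|S|$ remains. By monotonicity, it contains $S\setminus(T^*)'$, and it contains $S\cap T'$ for every $T\in\mathcal T$.

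\emph{The growth rounds.} Let $X$ be the current set, starting from $T^*$. With high probability, every $x\notin X$ with $W(x,X)\ge0.8$ is added, and every added vertex has $W(x,X)\ge0.6$. Adding a set $Z$ of such vertices decreases $W(X,\ov X)$ by at least $0.6|Z|-0.4|Z|$. At most $5W(T^*,\ov{T^*})$ vertices are therefore added in total.

A vertex of $S$ which is still missing after a round has $W(x,\ov X)>0.2$. If $|S\setminus X|\le\alpha|S|$, then by \eqref{eq:contract} there are at most $(\alpha/4+O(\eps/\lambda))|S|$ such vertices. Hence $|S\setminus(T^*)''|=O(\eps/\lambda+2^{-\sqrt{\log n}})|S|$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
Since $2(1-z)z^{2\tau}\le1/\tau$ for $z\in[0,1]$, we have
\[
\frac1d\sum_{\{x,y\}}w(x,y)\norm{g(x)-g(y)}^2\le\frac n\tau .
\]
Cut the vectors $(g(x),1)$ by a uniformly random hyperplane through the origin, and let $Y$ be the vertices on one side. As $g$ takes values in the unit ball, two vertices are separated with probability $\Theta(\norm{g(x)-g(y)})$. Hence $\E\,|Y||\ov Y|=\Omega(n^2)$, and both sides have size $\Omega(n)$ with some probability $p=\Omega(1)$. By Cauchy--Schwarz, $\E\,w(Y,\ov Y)=O(dn/\sqrt\tau)$. By Markov's inequality, $w(Y,\ov Y)=O(dn/\sqrt\tau)$ with probability at least $1-p/2$. Some hyperplane satisfies both conditions, and we take the smaller side.
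\end{proof}

\end{document}
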